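\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\ho}{\widehat{\otimes}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\diag}{\mathrm{diag}}

\title{Zeta morphisms for all odd rank two deformations}
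\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nakamura interpolated Kato's zeta morphisms over the universal deformation of an odd irreducible mod $p$ representation, under several local and global assumptions. For odd $p$ we remove these assumptions, irreducibility included. Zeta morphisms exist for every odd rank two family whose residual representation satisfies $H^0(\Q(\zeta_{p^\infty}),\rb^*)=0$. They exist for every odd family after multiplication by an explicit factor. For semisimple $\rb$ the condition is necessary. For $p=2$ we construct them over the Hecke algebra of every absolutely irreducible $\rb$. No $R=\T$ theorem is used.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Zeta morphisms for rank two families}
Fix a prime $p$ and a finite set of primes $\Sigma$ containing $p$. Let $f$ be a cuspidal newform of weight at least two, with Galois representation $\rho_f$. Kato \cite[Theorem 12.5]{Ka04} constructed a canonical map $\z(f)$ from $\rho_f^*$ to the rational Iwasawa cohomology of $\rho_f^*(1)$. Its dual exponentials are critical values of twists of the $L$-function of $f$. If $\rho_f$ is unramified outside $\Sigma$, we put
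$$\z_\Sigma(f):=\prod_{l\in\Sigma\setminus\{p\}}P_{f,l}(\sigma_l^{-1})\cdot\z(f),\qquad P_{f,l}(X):=\det(1-\mathrm{Frob}_lX\mid\rho_f^{I_l}).$$

The generalized Iwasawa main conjecture \cite{Ka93} predicts that these maps vary in arbitrary families. Nakamura \cite[Theorem 1.1]{Na} proved this for the universal deformation of an odd representation $\rb$ under the following assumptions:
\begin{itemize}
\item $p\geq5$, and $\rb|_{G_{\Q(\zeta_p)}}$ is absolutely irreducible;
\item $\rb|_{G_{\Q_p}}$ has only scalar endomorphisms;
\item $\rb|_{G_{\Q_p}}$ is not a twist of an extension of $1$ or $\overline\varepsilon^{\pm1}$ by $1$.
\end{itemize}
Our main theorem replaces them by a single condition. We write $\Sigma_n$ for the union of $\Sigma$ and the primes dividing $n$.

\begin{thm}\label{main}
Let $p$ be odd. Let $A$ be a complete Noetherian local $\OO$-algebra with finite residue field, and $\rho:G_{\Q,\Sigma}\to\GL_2(A)$ a continuous odd representation with reduction $\rb$. Put $P_l(X):=\det(1-\mathrm{Frob}_lX\mid\rho)$ for $l\notin\Sigma$.

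$(1)$ Assume that
\begin{equation}\tag{$*$}
H^0(\Q(\zeta_{p^\infty}),\rb^*)=0.
\end{equation}
Then there are $A$-linear maps
$$\z_{\Sigma,n}(\rho):\rho^*\to H^1_{\Iw}(\Z[1/\Sigma_n,\zeta_n],\rho^*(1))\qquad(n\geq1\text{ prime to }\Sigma)$$
with the following properties.
\begin{itemize}
\item[(i)] $\z_{\Sigma,n}(\rho)\circ\tau=\sigma_{-1}\z_{\Sigma,n}(\rho)$, where $\tau$ is complex conjugation.
\item[(ii)] For a prime $l\notin\Sigma$, the corestriction of $\z_{\Sigma,nl}(\rho)$ is $\z_{\Sigma,n}(\rho)$ if $l\mid n$, and $P_l(\sigma_l^{-1})\z_{\Sigma,n}(\rho)$ if $l\nmid n$.
\item[(iii)] At every continuous point $x:A\to\Qpb$ with $\rho_x\cong\rho_f$ for a cuspidal newform $f$ of weight at least two, $\z_{\Sigma,1}(\rho)$ specializes to $\z_\Sigma(f)$.
\end{itemize}

$(2)$ Do not assume $(*)$, and let $g\in G_\Q$ be such that $\varepsilon(g)$ has infinite order. Then there are maps satisfying {\rm(i)}, {\rm(ii)} and {\rm(iii)}, with $\z_\Sigma(f)$ replaced by $\det(1-g\mid\rho_f^*(1)\otimes\Lambda)\cdot\z_\Sigma(f)$.
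\end{thm}

The theorem applies to universal deformation rings and to universal lifting rings. Condition $(*)$ fails only if $\rb^*$ contains a power of $\overline\varepsilon$. In particular it holds for every irreducible $\rb$. For semisimple $\rb$ it cannot be weakened.

\begin{thm}\label{sharp}
Let $p$ be odd, and let $\rb:G_{\Q,\Sigma}\to\GL_2(\F)$ be odd and semisimple, not satisfying $(*)$. Then there are infinitely many newforms $f$, each with a lattice $\rho_f$ lifting $\rb$ and unramified outside $\Sigma$, such that $\z_\Sigma(f)$ does not map $\rho_f^*$ into $H^1_{\Iw}(\Z[1/\Sigma],\rho_f^*(1))$.

Hence, for odd semisimple $\rb$, the universal lifting of $\rb$ has maps satisfying {\rm(i)}, {\rm(ii)} and {\rm(iii)} if and only if $(*)$ holds.
\end{thm}

The next result also covers $p=2$.

\begin{thm}\label{hecke}
Let $p$ be any prime and let $\rb$ be odd and absolutely irreducible. Then the universal promodular deformation $\rho^\mm$, over the big Hecke algebra $\T_{\rb,\Sigma}$, has maps $\z_{\Sigma,n}(\rho^\mm)$ satisfying {\rm(i)}, {\rm(ii)} and {\rm(iii)}.
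\end{thm}

Applying Theorem \ref{main} to $A=\OO\times_{\OO/\varpi^m}\OO$ gives congruences with no condition at $p$.

\begin{corollary}
Let $p$ be odd. Let $\rho_f$ and $\rho_{f'}$ be $\OO$-lattices, unramified outside $\Sigma$, which are isomorphic modulo $\varpi^m$ and satisfy $(*)$. Then $\z_\Sigma(f)$ and $\z_\Sigma(f')$ are integral and agree modulo $\varpi^m$.
\end{corollary}

We now compare with earlier work. Besides \cite{Na}, the closest result is that of Colmez--Wang \cite{CW}. They factor completed cohomology integrally, and interpolate Kato's elements, when $\rb$ is absolutely irreducible and $\rb|_{G_{\Q_p}}$ is not scalar, with a further restriction for $p=2$. For the remaining irreducible $\rb$ their factorization holds after inverting $p$. Both papers work over the Hecke algebra and reach the deformation ring through $R=\T$ theorems. Such theorems are known in many cases (see \cite{Zh} for reducible $\rb$), but we need none. Fouquet--Wan \cite{FW} related Nakamura's maps to determinants of cohomology and proved the main conjecture under additional hypotheses. For reducible $\rb$, zeta morphisms over Hida families were studied by Fukaya--Kato \cite{FK24}, and their integrality for elliptic curves by Wuthrich \cite{Wu}.

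Three things are not proved here. We do not prove the generalized main conjecture itself, which says that the element $u$ of Proposition \ref{ratio} is a unit. We claim no uniqueness in Theorem \ref{main}, since we do not show that modular points are dense in the deformation space. For $p=2$ we prove only Theorem \ref{hecke}.

\subsection{Outline of the proof of the main theorem}
Nakamura divides an equivariant zeta morphism by the $\GL_2$-factors in Emerton's description of completed homology. His local assumptions come from that description. We avoid it, and show instead that the Hecke algebra $\T$ is \emph{saturated}: a function on newforms which preserves the integral homology at every level belongs to $\T$ (Theorem \ref{sat}). To prove this, we show that the local-local Dieudonn\'e module of the Igusa tower is free of rank one over $\hh[[F,V]]/(FV-p)$, where $\hh$ is a Hecke algebra. This gives a retraction from the ring of such functions to $\T$. Results of Pa\v{s}k\={u}nas--Tung \cite{PT}, valid for all $p$, show that the retraction is the identity. The use of Igusa curves in the ordinary case goes back to Mazur--Wiles \cite{MW}; see also \cite{Ca}.

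For irreducible $\rb$, the matrix entries of a normalized cocycle representing Kato's map are functions of this kind. This proves Theorem \ref{hecke}.

For Theorem \ref{main} we compare Kato's map with the vector of maximal minors of a complex computing Iwasawa cohomology, in the spirit of Burns--Sano \cite{BS}. We show that the ratio lies in $\T\ho\Lambda$. Vectors of minors lift along any surjection of coefficient rings, which is why $R=\T$ is not needed. In the reducible case we form the minors over a Cayley--Hamilton algebra and use the Ferrero--Washington theorem. In the irreducible case we use a rigidity property of Euler systems, close to that of Sakamoto--Kurihara \cite{SK}. The auxiliary primes there are chosen by the commutator method of Xu \cite{Xu}, who credits it to Fan--Wan and to a manuscript of OpenAI.

Theorem \ref{sharp} comes from the pole of the $p$-adic zeta function, which appears in the tame symbols of Beilinson's elements.

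\subsection{Contents of the article}
In \S2 we study completed homology, and in \S3 we prove saturation. Theorems \ref{hecke} and \ref{main} are proved in \S4, and Theorem \ref{sharp} in \S5. The appendix contains the rigidity statement.

\subsection*{Notation}
Let $E\subset\Qpb$ be finite over $\Q_p$, with integers $\OO$, uniformizer $\varpi$ and residue field $\F$. Our assertions descend along finite extensions of $\OO$, so we enlarge $\OO$ freely. We put $G:=G_{\Q,\Sigma}$, $G_p:=\GL_2(\Q_p)$ and $\Sigma_0:=\Sigma\setminus\{p\}$. The cyclotomic character is $\varepsilon$, $\mathrm{Frob}_l$ is geometric, and $\sigma_a$ raises roots of unity to the power $a$. References to \cite{Na} follow the arXiv version.

Let $\Lambda_n:=\OO[[\mathrm{Gal}(\Q(\zeta_{np^\infty})/\Q)]]$, on which $g\in G_\Q$ acts by $[g]^{-1}$, and $\Lambda:=\Lambda_1$. For a compact $G$-module $W$ put $\mathbf W:=W(1)\ho\Lambda$. Then $H^i(G,\mathbf W)=H^i_{\Iw}(\Z[1/\Sigma],W(1))$. We write $\mathbf g$ for the action of $g$ on $\mathbf W$.

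Let $\Lambda^\sharp$ be the localization of $\Lambda$ at the elements which are non-zero divisors modulo $\varpi$. Then $\Lambda^\sharp\cap\Lambda[1/p]=\Lambda$. For odd $p$, $\Lambda^\sharp$ is a product of discrete valuation rings with residue field $\F((X))$. If $W$ is free over $A$ and $\varepsilon(g)$ has infinite order, then $\det(\mathbf g-1)$ is a non-zero divisor modulo $\mm_A$. It is therefore a non-zero divisor of $A\ho\Lambda$, and a unit of $A\otimes\Lambda^\sharp$ if $A$ is finite over $\OO$. The same holds for $P_l(\sigma_l^{-1})$.

\section{Completed homology of modular curves}

\subsection{Definitions}
Until the end of \S\ref{sratio} we fix an odd semisimple $\rb:G\to\GL_2(\F)$. A \emph{newform} is now a cuspidal newform of weight at least two with $\rho_f$ unramified outside $\Sigma$ and with semisimplified reduction $\rb$. We put $V_f:=\rho_f[1/p]$. The Swan conductor of $\rho_f$ at $l\neq p$ depends only on $\rb$. So we can fix $N$, with set of prime divisors $\Sigma_0$, such that the level of every newform, multiplied by $\prod_{l\in\Sigma_0}l^2$, divides some $Np^m$.

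For $m\geq3$ let $H_m$ be the localization at $\rb$ of $H^1(Y(Np^m)_{\overline\Q},\OO(1))$, with the Hecke action of \cite[\S2.3]{Na}. Put $\tH:=\varprojlim H_m$, and let $\delta\in\tH$ be the modular symbol $\{0,\infty\}$. Put $K:=\GL_2(\Z/N)\times\GL_2(\Z_p)$ and $K_m:=1+p^mM_2(\Z_p)$. Manin's presentation of homology relative to the cusps gives
\begin{equation}\label{manin}
\tH=\OO[[K]]\delta,\qquad H_m=\tH_{K_m}.
\end{equation}
The center acts through $C:=((\Z/N)^\times\times\Z_p^\times)/\{\pm1\}$. For a finite order character $\xi$ of $C$, let $\tH_\xi$ be the module of $\xi$-coinvariants.

Let $f$ have weight $k$. By \cite[Lemma 2.10]{Na}, $\mathrm{Sym}^{k-2}(E^2)^*\otimes\tH$ surjects onto the $\rb$-part of the weight $k$ cohomology of $Y(Np^m)$. A \emph{classical map} $\pi:\tH\to V_f^*$ is a map $x\mapsto\mathrm{pr}(e\otimes x)$. Here $e$ is a monomial, and $\mathrm{pr}$ is a Hecke and Galois equivariant map from that cohomology to $V_f^*$. By \eqref{manin}, the vectors $\pi(\delta)$ span $V_f^*$.

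\subsection{A dense set of newforms}
Let $\PP$ be the set of newforms $f$ of weight two such that
\begin{itemize}
\item $\rho_f|_{G_{\Q_p}}$ is absolutely irreducible, and
\item the local component at $p$ is a principal series for two characters whose ratio is non-trivial on $1+p^3\Z_p$.
\end{itemize}
These forms have potentially good reduction at $p$. They have no CM, since CM would make $\rho_f|_{G_{\Q_p}}$ reducible or the ratio quadratic. Let $L_m$ be the image of $H_m$ in the part of $H_m[1/p]$ belonging to $\PP$.

\begin{lemma}\label{dense}
$(1)$ The classical maps attached to the forms in $\PP$ with central character $\xi$ have no common kernel on $\tH_\xi$.

$(2)$ The map $\tH\to\varprojlim L_m$ is an isomorphism.
\end{lemma}
\begin{proof}
Since $H_m$ is torsion free and $C$ acts on it through a finite group, (2) follows from (1) and compactness.

For (1), take $m_0\geq3$ with $\xi$ trivial on $1+p^{m_0}\Z_p$. Let $\Omega$ be the Iwasawa algebra of $K_{m_0}$ modulo its center. It is a Noetherian domain. The group $C$ acts freely on the tower, and $Y(Np^{m_0})(\mathbb C)/C$ has the homotopy type of a finite graph. So, before localization, $\tH_\xi$ is the cokernel of a map of finite free $\Omega$-modules. The cokernel $H_0$ of the transposed map is a completed homology group in degree zero, and is finitely generated over $\OO$. The group has dimension three, so $\mathrm{Ext}^1_\Omega(H_0,\Omega)=0$. This Ext group is the kernel of the map from $\tH_\xi$ to its bidual. Hence $\tH_\xi$ embeds in a free $\Omega$-module.

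Let $\mathcal N$ be the Pontryagin dual of $\mathrm{Ind}_{\overline B}^{G_p}\mathrm{Ord}_B(\tH_\xi^\vee)$. It receives a map from $\tH_\xi$. Ordinary parts are admissible \cite{Em}, so $\mathcal N$ is a torsion $\Omega$-module. If (1) fails, the common kernel therefore contains some $x\neq0$ with zero image in $\mathcal N$.

We follow an idea of \cite{EP}. Let $\psi_m$ be a character of $K_m$, trivial on the center, which is the product of $1+p^mX\mapsto\zeta_p^{X_{22}}$ and a character of the determinant. It is residually trivial. Some coordinate of $x$ is $\varpi^ay$, with $y\in\Omega$ non-zero modulo $\varpi$. For large $m$ the image of $y$ in the $\psi_m$-coinvariants of $\Omega$ is non-zero, as one sees on the residue field. So $x$ has non-torsion image in the $\psi_m$-coinvariants of $\tH_\xi$. Thus $x$ pairs non-trivially with an irreducible $G_p$-subrepresentation $\sigma$ of $\varinjlim_mH^1_c(Y(Np^m),\Qpb)$ containing $\psi_m^{-1}$.

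By \cite[14.2]{BH}, $\sigma$ is a principal series for two characters whose ratio is non-trivial on $1+p^m\Z_p$. Suppose that $\sigma$ is Eisenstein, or comes from a form with $\rho_f|_{G_{\Q_p}}$ reducible. Then $\sigma$ is the unnormalized smooth induction of a unitary character. Its embedding extends to the continuous induction \cite[\S2.2]{BE}, so the pairing with $\sigma$ factors through $\mathcal N$. This is impossible. Hence $\sigma$ comes from $\PP$, which contradicts the choice of $x$.
\end{proof}

Let $\T_m$ be the $\OO$-algebra generated by the Hecke operators outside $\Sigma$ on $L_m$, and put $\T:=\varprojlim\T_m$. By the lemma, $\T$ is the big Hecke algebra $\T_{\rb,\Sigma}$ acting on $\tH$. It is a ring of functions on $\PP$. Every newform $f$ gives a point $x_f$ of $\T$. As a quotient of a pseudo-deformation ring \cite{Ch}, $\T$ is Noetherian. Let $\mm$ be its maximal ideal.

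\subsection{Eigenvectors in completed cohomology}
We use two results on the $p$-adic local Langlands correspondence, both valid for every $p$. Let $\mathfrak B$ be a block of smooth $\OO$-torsion representations of $G_p$ with a fixed central character. Let $R_{\mathfrak B}$ be the corresponding pseudo-deformation ring of $G_{\Q_p}$, with fixed determinant.
\begin{itemize}
\item[(a)] $R_{\mathfrak B}$ maps to the center of $\mathfrak B$, and an admissible object killed by its maximal ideal has finite length \cite[Theorem 1.3]{PT}.
\item[(b)] For $f\in\PP$, the universal unitary completion $\widehat\sigma_f$ of the local component at $p$ is admissible and irreducible. The ring $R_{\mathfrak B}$ acts on it through the pseudo-character of $\rho_f|_{G_{\Q_p}}$, in a normalization independent of $f$. It is the only irreducible admissible unitary Banach representation on which $R_{\mathfrak B}$ acts in this way. See \cite{BB}, \cite{CDP} and \cite[\S6]{PT}.
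\end{itemize}

\begin{prop}\label{eigen}
Let $H$ be $\tH$ or, if $p$ is odd, one of the eigenspaces $\tH^\pm$ of $\tau$. Let $S$ be a commutative $\T$-algebra of continuous $G_p$-endomorphisms of $H$. Let $y:S\to\Qpb$ be a homomorphism extending $x_f$, with $f\in\PP$. Then $S$ acts through $y$ on a non-zero linear form $H_{K_m}\to\Qpb$, for some $m$.
\end{prop}
\begin{proof}
We first repeat an argument of Pan \cite[\S6.3]{Pan}. By (b) and Lemma \ref{dense}(1), $\tH_\xi^\vee$ lies in the block attached to $\rb|_{G_{\Q_p}}$. For the same reason, the action of $R_{\mathfrak B}$ through the center agrees with its action through $\T$. Take for $\xi$ the Teichm\"uller lift of the central character of $\tH/\mm\tH$. Then (a) shows that $H^\vee[\mm]$ has finite length.

Hence every $H^\vee[\mm^i]$ has finite length, with constituents in a fixed finite set. Let $\mathcal I$ be the sum of the injective envelopes of these constituents, in the category of locally finite smooth representations. Put $\mathbf m:=\Hom_{G_p}(H^\vee,\mathcal I)$. This is a compact $\T$-module, and $\mathbf m/\mm\mathbf m=\Hom_{G_p}(H^\vee[\mm],\mathcal I)$ is finite. So $\mathbf m$ is finitely generated over $\T$. The ring $S$ acts faithfully on $\mathbf m$, and is therefore finite over $\T$.

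We may assume that $y$ takes values in $\OO$. Let $\mathfrak y$ be its kernel. As $\mathbf m$ is faithful, no power of $p$ kills $\mathbf m/\mathfrak y\mathbf m=\Hom_{G_p}(H^\vee[\mathfrak y],\mathcal I)$. So no power of $p$ kills $H/\mathfrak yH$. The admissible Banach representation $\Hom^{\rm cont}(H/\mathfrak yH,E)$ is thus non-zero. It has the central character of $f$, and $R_{\mathfrak B}$ acts on it through $\rho_f|_{G_{\Q_p}}$. By (b), an irreducible closed subrepresentation of it is $\widehat\sigma_f$. This contains non-zero smooth vectors.
\end{proof}

\section{Saturation of the Hecke algebra}

A function $u:\PP\to\Qpb$ acts on $L_m\otimes\Qpb$, by $u(f)$ on the part belonging to $f$.

\begin{thm}\label{sat}
If $u$ preserves $L_m$ for all $m$, then $u\in\T$. For odd $p$ it suffices that $u$ preserve $L_m^+$ for all $m$, or $L_m^-$ for all $m$.
\end{thm}

\subsection{The Dieudonn\'e module of the Igusa tower}
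Let $X_m$ be the smooth $\Z_p$-model of $X_1(Np^m)$ classifying embeddings of $\mu_{Np^m}$. Its special fiber is the ordinary locus of the Igusa curve $I_m$, which is smooth, projective and geometrically connected over $\F_p$. The tower $(I_m)_{m\geq3}$ is a $\Z_p$-extension, totally ramified at the supersingular points \cite[Chapter 12]{KM}.

Let $\hh_m\subset\End(J_1(Np^m))\otimes\Z_p$ be generated by the diamond operators and the $T_n$ with $p\nmid n$. We normalize them to act on the cotangent space by the usual formulas. Put $\hh:=\varprojlim\hh_m$.

Let $\D_m$ be the covariant Dieudonn\'e module of the local-local part of $\mathrm{Jac}(I_m)[p^\infty]$. It is a finite free $\Z_p$-module with commuting, topologically nilpotent operators $F$ and $V$ such that $FV=p$. The quotient $\D_m/V\D_m$ is dual to the part of $H^0(I_m,\Omega^1)$ on which the Cartier operator is nilpotent. Under this duality $F$ is the transpose of the Cartier operator. Put $\D:=\varprojlim\D_m$, using the Albanese maps.

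\begin{lemma}\label{igusa}
$(1)$ The ring $\hh_m$ acts on $\D_m$. If $t\in\hh_m$ is divisible by $p^a$ on $H^1(X_1(Np^m),\Z_p)$, then it is divisible by $p^a$ on $\D_m$.

$(2)$ $\D$ is free of rank one over $\mathcal D:=\hh[[F,V]]/(FV-p)$.
\end{lemma}
\begin{proof}
(1) Pass to a finite extension of $\Q_p$ over which $X_1(Np^m)$ is semistable. The abelian part $B$ of the reduction of $J_1(Np^m)$ is the product of the Jacobians of the normalized components. If $I_m$ has positive genus, it is one of these components. The inclusion $\mathrm{Jac}(I_m)\subset B$ is given by lifting divisors of degree zero to $X_m$ and specializing their classes. It is Hecke equivariant, since our correspondences are finite flat on $X_m$.

We may assume that $t$ is an integral combination of Hecke operators. It kills the $p^a$-torsion of $J_1(Np^m)$, so it is $p^a$ times an endomorphism of $J_1(Np^m)$. Hence it kills the group scheme $B[p^a]$, and so $\mathrm{Jac}(I_m)[p^a]$.

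(2) The module $\D/V\D$ is dual to the space $\mathcal V$ of differentials in $\bigcup_mH^0(I_m,\Omega^1)$ killed by a power of the Cartier operator. Lift the functional $a_1$ to $\D$. This defines a map $\mathcal D\to\D$. Its reduction modulo $V$ is dual to
$$\mathcal V\to\bigoplus_{j\geq0}\Hom^{\rm cont}(\hh,\F_p),\qquad\omega\mapsto\big(t\mapsto a_{p^j}(t\omega)\big)_j.$$
This map is injective by the $q$-expansion principle.

To prove surjectivity, fix $j$ and a functional on $\hh_m/p$, and lift it to $\lambda:\hh_m\to\Z_p$. There is $h\in S_2(\Gamma_1(Np^m),\Q_p)$ with $\lambda(t)=a_1(th)$. Then
$$h':=\sum_{p\nmid n}a_n(h)q^{np^j}$$
is a weight two cusp form of level $Np^{m'}$, where $m'=m+j+2$. Its coefficients $\lambda(T_n)$ are integral. So $h'$ reduces to a differential on $I_{m'}$ with poles only at supersingular points.

In a totally ramified $\Z_p$-extension of local fields the conductors are unbounded. Hence the valuation of the different, normalized on the base, tends to infinity. The reduction of $h'$ therefore becomes regular on some higher Igusa curve, and lies in $\mathcal V$. Its image is $\lambda\bmod p$ in the $j$-th place and zero elsewhere.

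So $\mathcal D\to\D$ is bijective modulo $V$. It is surjective by Nakayama's lemma. Since $V$ is injective on $\D$, the kernel equals $V$ times itself, and so vanishes.
\end{proof}

\subsection{Proof of Theorem \ref{sat}}
We may assume $\sqrt p\in\OO$. Let $S$ be the ring of functions satisfying the hypothesis, and let $H$ be $\tH$ or $\tH^\pm$ accordingly. By Lemma \ref{dense}(2), $S$ acts faithfully and continuously on $H$. It commutes with $\T$, with $G_p$, and with the Hecke operators at the primes dividing $N$. If $H=\tH$, it also commutes with $G$.

By \eqref{manin}, $u\in S$ acts on $H_m$, respectively $H_m^\pm$. The part belonging to any weight two newform $f$, in $\PP$ or not, is absolutely irreducible under the operators just listed. So $u$ acts on it by a scalar. This scalar is independent of $m$, and is $u(f)$ if $f\in\PP$. Thus $u$ acts on the cuspidal cohomology as a rational Hecke operator outside $\Sigma$.

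On each component, $X(Np^m)\to X_1(Np^m)$ is totally ramified at a cusp. So the cohomology of $X_1(Np^m)$ is a saturated sublattice of that of $X(Np^m)$. Hence $u$ preserves $H^1(X_1(Np^m),\OO)_{\rb}$, or one of its two sign components.

In the second case $p$ is odd. Poincar\'e duality twisted by the Atkin--Lehner involution puts the two components in perfect duality, and makes Hecke operators self-adjoint. So $u$ preserves the other component too.

By Lemma \ref{igusa}(1), $u$ acts on every $(\D_m\otimes\OO)_{\rb}$. These actions are compatible, and commute with $\mathcal D$. Lemma \ref{igusa}(2) then gives a homomorphism of $\T$-algebras $S\to(\mathcal D\otimes\OO)_{\rb}$.

By the choice of $N$, removing the Euler factors at $\Sigma_0$ from a newform gives an eigenform of level $Np^m$ for some $m$. So there is a homomorphism $(\hh\otimes\OO)_{\rb}\to\T$ which is the identity on the operators outside $\Sigma$ and kills $T_l$ for $l\in\Sigma_0$. Sending $F$ and $V$ to $\sqrt p$, we obtain a homomorphism of $\T$-algebras
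$$r:S\to\T.$$

Let $f\in\PP$. By Proposition \ref{eigen}, $S$ acts through $x_f\circ r$ on a non-zero linear form on some $H_{K_m}$. This linear form has the Hecke eigenvalues of $f$, so $u$ acts on it by $u(f)$. Hence $u(f)=x_f(r(u))$ for all $f\in\PP$, that is, $u=r(u)\in\T$. \qed

\section{Zeta morphisms for rank two families}

\subsection{Kato's classes and normalized cocycles}
We recall four facts. They need no assumption on $p$ or $\rb$. We regard a map satisfying (i) as a $\Lambda_n$-linear map on $V_f^*\otimes\Lambda_n$.

\begin{itemize}
\item[(K1)] The module $H^1_\Iw(\Z[1/\Sigma],\rho_f^*(1))[1/p]$ is free of rank one over $\Lambda[1/p]$, with scalars extended to the coefficients of $f$. The module $H^2_\Iw$ is torsion \cite[Theorem 12.4]{Ka04}.

\item[(K2)] There are maps $\z_{\Sigma,n}(f):V_f^*\to H^1_\Iw(\Z[1/\Sigma_n,\zeta_n],\rho_f^*(1))[1/p]$ satisfying (i) and (ii), with $\z_{\Sigma,1}(f)=\z_\Sigma(f)$ \cite[Appendix A]{Na}.

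\item[(K3)] For $f\in\PP$, the image of $\z_\Sigma(f)$ lies in $\mathrm{Char}(H^2_\Iw)\cdot H^1_\Iw[1/p]$, for cohomology over $\Z[1/\Sigma]$. This is \cite[Theorem 12.5(3)]{Ka04}. The local error term there vanishes, because $f$ has potentially good reduction. The factors $P_{f,l}(\sigma_l^{-1})$ account for the local $H^2$ at $l\in\Sigma_0$.

\item[(K4)] For $c>1$ prime to $6nNp$, the Beilinson elements $\{{}_cg_{1/M,0},{}_cg_{0,1/M}\}$ define a class ${}_cz_n\in H^1_\Iw(\Z[1/\Sigma_n,\zeta_n],\tH(1))$. Put
$${}_c\delta_n:=\big(c^2-\diag(c,1)^*\otimes\sigma_c\big)\big(c^2-\diag(1,c)^*\otimes\sigma_c\big)(\delta\otimes1)\in\tH\ho\Lambda_n.$$
For every classical map $\pi:\tH\to V_f^*$,
$$\pi({}_cz_n)=\z_{\Sigma,n}(f)\big(\pi({}_c\delta_n)\big).$$
\end{itemize}

Fact (K4) is Kato's zeta value formula in the form of \cite[\S3]{Na}. See Proposition 3.8 there, and the comparison of dual exponentials in the proof of Proposition 3.15, which does not use $\rb$. The powers of $c$ are dictated by ${}_cg_{\alpha,\beta}=g_{\alpha,\beta}^{c^2}/g_{c\alpha,c\beta}$, and agree with \cite[13.9]{Ka04} after twisting. In \cite[Proposition 3.8]{Na} they are printed with a shift by one.

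If $c\equiv1$ modulo the level of $\pi$, then $\pi({}_c\delta_n)$ is $\pi(\delta)$ times two factors $c^2-c^a\sigma_c$. These factors are non-zero divisors modulo $\varpi$. By \eqref{manin} we obtain, for $c\equiv1\bmod Np^m$:
\begin{equation}\label{int}
(c^2-\sigma_c)^2\textstyle\bigoplus_f\z_{\Sigma,n}(f)\ \text{ maps }L_m\text{ to classes with coefficients in }L_m(1).
\end{equation}

Let $\EE$ be the image of $\T[[G]]$ in $\prod_{f\in\PP}\End(V_f^*)$. It is a Cayley--Hamilton algebra, finite over $\T$ \cite[Proposition 3.6]{WE}. By Lemma \ref{dense} it acts on $\tH$, and hence on $V_f^*$ for every newform. Put $\mathbf E:=\EE\ho\Lambda$, and write $a^\dagger:=\mathrm{tr}(a)-a$ for $a\in\mathbf E$.

Fix $g\in G$ with $\varepsilon(g)$ of infinite order. For an $\EE$-module $W$ and a cocycle $\kappa:G\to\mathbf W$, put
\begin{equation}\label{norm}
\kappa^g(h):=\det(\mathbf g-1)\kappa(h)-(\mathbf h-1)(\mathbf g-1)^\dagger\kappa(g).
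\end{equation}
This cocycle vanishes at $g$ and represents $\det(\mathbf g-1)[\kappa]$. It depends only on the class $[\kappa]$, and is natural in $W$. Applying this to $\z_\Sigma(f)$ gives a cocycle
$$Z_f:G\to\End(V_f^*)\otimes\Lambda.$$

\begin{lemma}\label{prop}
Suppose that $Z:G\to\mathbf E$ specializes to $Z_f$ for all $f\in\PP$. Then
\begin{equation}\label{ident}
Z(h)\cdot{}_c\delta_1=({}_cz_1)^g(h)\quad\text{in }\tH\ho\Lambda,
\end{equation}
and $Z$ specializes to $Z_f$ for every newform $f$.
\end{lemma}
\begin{proof}
By (K4), \eqref{ident} holds after applying the classical maps attached to $\PP$. These are jointly injective by Lemma \ref{dense}. Now apply to \eqref{ident} a classical map $\pi$ attached to an arbitrary $f$, with $c\equiv1$ modulo its level. By (K4), $Z(h)$ and $Z_f(h)$ agree on $\pi(\delta)$. These vectors span $V_f^*$.
\end{proof}

\subsection{Proof of Theorem \ref{hecke}}
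Let $\rb$ be absolutely irreducible. Then $\EE=M_2(\T)$, and $L_m=(\rho^\mm)^*\otimes_\T M_m$ for some $\T$-module $M_m$.

Work on one local factor of $\Lambda_n$. There is $g'\in G_\Q$ such that $g'-1$ is invertible on $(\rho^\mm)^*(1)\ho\Lambda_n$. Otherwise a twist of $\rb^*$ would have the eigenvalue $1$ everywhere, and would be reducible. So every cohomology class has a unique representative vanishing at $g'$.

Represent $\z_{\Sigma,n}(f)$ in this way by a cocycle $\kappa_f$ with values in $2\times2$ matrices. Fix $h$, and consider an entry of $\kappa_f(h)$ as a function of $f\in\PP$. It acts on $M_m\otimes\Lambda_n[1/p]$. By \eqref{int}, its product with a non-zero divisor modulo $\varpi$ preserves $M_m\otimes\Lambda_n$. So the entry itself preserves $M_m\otimes\Lambda_n$, and hence $L_m\otimes\Lambda_n$. By Theorem \ref{sat}, applied to each coefficient, it lies in $\T\ho\Lambda_n$.

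We obtain a cocycle $\kappa$ with values in $M_2(\T\ho\Lambda_n)$. It is continuous, because it is so at each finite level. It defines $\z_{\Sigma,n}(\rho^\mm)$. Properties (i) and (ii) are identities between cocycles vanishing at a suitable $g'$. They hold because they hold for every $f\in\PP$. Property (iii) follows from Lemma \ref{prop}, applied to $Z=\kappa^g$ for $n=1$, and from the torsion freeness in (K1). \qed

\subsection{Vectors of minors}
From now on $p$ is odd. For a compact $G$-module $M$, let $R\Gamma_g(M)$ be the fiber of the restriction map
$$R\Gamma(G,M)\to[M\xrightarrow{g-1}M].$$
Its cohomology lies in degrees $1$ and $2$, and $H^1_g(M)$ is the group of cocycles vanishing at $g$. We also allow the symbol $g=\emptyset$, provided that $H^0$ vanishes for the reduction of $M$ at every maximal ideal. It stands for $R\Gamma(G,M)$, with $\det(\mathbf g-1)$ read as $1$.

Let $M=\mathbf W$, where $W$ is odd and free of rank two over a finite product $A$ of complete local rings. Put $B:=A\ho\Lambda$ and $Y(W):=(W\ho\Lambda)^{\tau=1}$. Then $Y(W)$ is free of rank one over $B$. The $A$-linear maps on $W$ satisfying (i) are the same as the $B$-linear maps on $Y(W)$.

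By Tate's Euler characteristic formula, $R\Gamma_g(\mathbf W)\simeq[B^{h+1}\xrightarrow{d}B^h]$. The vector $\Delta$ of signed maximal minors of $d$ lies in $\ker d$. We put
$$\MM_g(W):=\Hom_B(Y(W),B)\cdot\Delta\subset\Hom_B(Y(W),H^1_g(\mathbf W)).$$
Two such complexes become isomorphic after adding identity complexes, so $\MM_g(W)$ does not depend on the choice. A surjection $A\to A'$ induces a surjection $\MM_g(W)\to\MM_g(W\otimes_AA')$.

\begin{lemma}\label{minors}
$(1)$ If $\MM_\emptyset(W)$ is defined, the image of $\MM_g(W)$ in $\Hom_B(Y(W),H^1(G,\mathbf W))$ is $\det(\mathbf g-1)\MM_\emptyset(W)$.

$(2)$ Replacing $\Sigma$ by $\Sigma\cup\{l\}$ multiplies $\MM_g(W)$ by $\det(1-\mathrm{Frob}_l^{-1}\mid W\ho\Lambda)$. For $W=\rho^*$ this factor is $P_l(\sigma_l^{-1})$.
\end{lemma}
\begin{proof}
In each case the new complex is given by a block triangular matrix with diagonal blocks $d$ and a $2\times2$ matrix. This matrix is $\mathbf g-1$ in (1). In (2) it is $1-\mathrm{Frob}_l^{-1}$ on $W\ho\Lambda$, by the localization triangle. Expand the minors.
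\end{proof}

\subsection{Comparison with Kato's maps}\label{sratio}
We first construct a generator of $\MM_g$ over $\EE$. The complex $R\Gamma_g(\EE(1)\ho\Lambda)$ is a perfect complex of right $\mathbf E$-modules. It computes $R\Gamma_g(\mathbf W)$ by tensor product, for every finitely generated $\EE$-module $W$ \cite[Proposition 1.6.5]{FK06}. Write it as $[Q^1\to Q^2]$, with $Q^1$ and $Q^2$ projective.

The Euler characteristic formula, applied to the simple modules, gives $Q^1\cong Q^2\oplus Y(\EE)$. Here $Y(\EE)=\mathbf e\mathbf E$, with $\mathbf e=(1+\tau\sigma_{-1})/2$. We may assume $Q^1=\mathbf E^r$. The differential, followed by $Q^2\subset Q^1$, is then a matrix $D\in M_r(\mathbf E)$.

In the rank two representations, $D$ becomes a $2r\times2r$ matrix. By Amitsur's formula \cite{Ch}, its characteristic polynomial has coefficients in $\T\ho\Lambda$. By the Cayley--Hamilton formula, its adjugate $D^\dagger$ therefore lies in $M_r(\mathbf E)$. We have $DD^\dagger=\det D=0$. So $D^\dagger$ restricts to a map $Y(\EE)\to H^1_g(\EE(1)\ho\Lambda)$. This gives maps
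$$\mathsf z_W:Y(W)\to H^1_g(\mathbf W),$$
natural in the $\EE$-module $W$. If $W$ is a rank two family whose pseudo-character comes from $\T$, then $\mathsf z_W$ generates $\MM_g(W)$.

By (K1), for every newform $f$ there is a unique $u(f)$ in the total ring of fractions such that $Z_f=u(f)\,\mathsf z_{\rho_f^*}$.

\begin{prop}\label{ratio}
There is $u\in\T\ho\Lambda$ which specializes to $u(f)$ at every newform $f$. In particular, the cocycle $Z:=u\,\mathsf z_\EE(\mathbf e):G\to\mathbf E$ specializes to $Z_f$ for all $f$, and satisfies \eqref{ident}.
\end{prop}
\begin{proof}
By Lemma \ref{prop} it suffices to treat $f\in\PP$. For $W=\rho_f^*$ there is an exact sequence
$$0\to H^1_g\to H^1\to\mathbf W/(\mathbf g-1)\to H^2_g\to H^2\to0.$$
At a height one prime not containing $p$, the vector $\Delta$ generates $\mathrm{Char}(H^2_g)H^1_g$. By the sequence, this module is $\det(\mathbf g-1)\mathrm{Char}(H^2)H^1$. So (K3) shows that $u(f)$ has no pole at such a prime. It remains to work over $\Lambda^\sharp$. There $\mathbf g-1$ is invertible, so that $R\Gamma_g=R\Gamma$.

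Suppose that $\rb$ is irreducible. Specialize the maps of Theorem \ref{hecke} to $A=\T_m$. Proposition \ref{rigid} of the appendix gives $u\in\T_m\otimes\Lambda^\sharp$. Hence $u\in\T_m\otimes\Lambda$ for all $m$, as required.

Suppose that $\rb$ is reducible. The simple $\EE$-modules are the two characters $\chi$ in $\rb^*$. By the Ferrero--Washington theorem \cite{FeW}, $H^2_\Iw(\Z[1/\Sigma],\chi(1))$ is finite for each of them. So $Q^1\to Q^2$ becomes surjective over $\Lambda^\sharp$. Hence $W\mapsto H^1_g(\mathbf W)\otimes\Lambda^\sharp$ is exact on $\EE$-modules finite over $\OO$. The functor $W\mapsto Y(W)\otimes\Lambda^\sharp$ is also exact.

For $W=\rb^*$, the map $\mathsf z_W\otimes\Lambda^\sharp$ is bijective, because the minors of a surjective matrix generate its kernel. By naturality it is bijective for each $\chi$. By d\'evissage and Nakayama's lemma it is bijective for $W=L_m$.

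By \eqref{int}, $\mathsf z_{L_m}\circ u$ maps $Y(L_m)\otimes\Lambda^\sharp$ into $H^1_g(L_m(1)\otimes\Lambda)\otimes\Lambda^\sharp$. Hence $u$ preserves $Y(L_m)\otimes\Lambda^\sharp$. Since it has no pole away from $p$, it preserves $Y(L_m)$.

On each local factor $\OO[[X]]$ of $\Lambda$, the module $Y(L_m)$ is $L_m^\pm\otimes\OO[[X]]$, with a sign independent of $m$. By Theorem \ref{sat}, every coefficient of the power series $u$ lies in $\T$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We treat (1) and (2) together, taking $g=\emptyset$ in (1).

Put $A_n:=A[\mathrm{Gal}(\Q(\zeta_n)/\Q)]$ and $W_n:=\rho^*\otimes_AA_n$, with the action twisted by $[\cdot]^{-1}$. Then $W_n(1)\ho\Lambda=\rho^*(1)\ho\Lambda_n$. Since $n$ is prime to $\Sigma$, condition $(*)$ for $\rb$ implies that $\MM_\emptyset(W_n)$ is defined. We form $\MM_g(W_n)$ using $G_{\Q,\Sigma_n}$. It is a compact module.

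Call a continuous point $x:A_n\to\Qpb$ modular if $W_{n,x}\cong\rho_f^*$ for a cuspidal newform $f$ of weight at least two. Let $\mathcal S_n\subset\MM_g(W_n)$ be the closed set of elements whose class specializes to $\det(\mathbf g-1)\z_{\Sigma_n}(f)$ at every modular point.

We claim that $\mathcal S_n$ is not empty. By compactness it suffices to treat a finite set of modular points. Let $A'$ be the image of $A_n$ in the product of their coefficient rings. Each local factor of $A'$ contains the traces and determinants of Frobenius elements. It is therefore an algebra over the Hecke algebra $\T$ of its residual representation, formed with $\Sigma_n$. The corresponding algebra $\EE$ acts on that factor of $W_n\otimes A'$.

In case (2), Proposition \ref{ratio} gives an element $u\,\mathsf z\in\MM_g(W_n\otimes A')$ with the required specializations. In case (1), apply the proposition with an auxiliary $g$, and divide by $\det(\mathbf g-1)$ using Lemma \ref{minors}(1). The specializations are then correct by (K1). Finally, lift the element along the surjection $\MM_g(W_n)\to\MM_g(W_n\otimes A')$. This proves the claim.

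Corestriction is base change along $A_{nl}\to A_n$. If $l\mid n$, it maps $\MM_g(W_{nl})$ onto $\MM_g(W_n)$. If $l\nmid n$, it maps it onto $P_l(\sigma_l^{-1})\MM_g(W_n)$, by Lemma \ref{minors}(2). This Euler factor is a non-zero divisor on $H^1_g$, which is a submodule of a free module. So we may divide by it.

We obtain a projective system of compact modules $\MM_g(W_n)$. Its transition maps send $\mathcal S_{nl}$ to $\mathcal S_n$, because Kato's maps for $\Sigma_{nl}$ and $\Sigma_n$ differ by the same Euler factor. A projective limit of non-empty compact sets is non-empty. Any element of $\varprojlim\mathcal S_n$ gives maps satisfying (i), (ii) and (iii). \qed

\section{The pole in the residually reducible case}

We prove Theorem \ref{sharp}. We view characters of $(\Z/N)^\times\times\Z_p^\times$ as Galois characters, through $\sigma_a\mapsto a$.

Write $\rb^*=\overline\theta_1\overline\varepsilon\oplus\overline\theta_2$, where $\theta_1$ is a power of the Teichm\"uller character. Let $\theta_2$ be a lift of $\overline\theta_2$ of finite order which is wildly ramified at $p$. We may still change it by characters of $\Z_p^\times$ of $p$-power order. As $\rb$ is odd, $\theta_1\theta_2$ is even. We may assume that the conductor of $\theta_2$ divides $Np^{m_0}$. Put
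$$s_0:=\theta_1^{-1}\varepsilon^{-2}.$$

\subsection{The boundary of Kato's class}
Let $x_{a,b}$ be the cusp of $X(M)$ given by the Tate curve with basis $(q^{a/M},\zeta_M^b)$, for $a,b\in(\Z/M)^\times$. Define $\beta:\tH\to\OO$ as follows. Take the boundary at level $Np^{m_0}$, send $x_{a,b}$ to $\theta_1(a)\theta_2(b)$, and send the other cusps to $0$.

The group $G$ acts on this quotient through $\theta_2$. The Hecke operators outside $\Sigma$ act with Eisenstein eigenvalues, and the center acts through $\theta_1\theta_2$. So this quotient is an $\EE$-module with pseudo-character $\theta_1\varepsilon\oplus\theta_2$.

Let $s$ be a character of $\Z_p^\times$ close to $s_0$. Let $\beta_s$ be the composite of $\beta\otimes1$ with the specialization of $\Lambda$ on which $G$ acts by $s$. The boundary of $\delta$ is, up to sign, $x_{1,1}$ minus a cusp killed by $\beta$. Hence
\begin{equation}\label{bdelta}
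\beta_s({}_c\delta_1)=\pm\big(c^2-(\theta_1s)(c)^{-1}\big)\big(c^2-(\theta_2s)(c)^{-1}\big).
\end{equation}
This vanishes at $s=s_0$.

\begin{lemma}\label{bdry}
For a suitable choice of $\theta_2$, the class $\beta_{s_0}({}_cz_1)$ is non-zero in $H^1(G,E(\theta_2\varepsilon s_0))$.
\end{lemma}
\begin{proof}
The boundary of the Chern class of a symbol is the Kummer class of its tame symbol. We compute at level $M=Np^m$, using the product formula for Siegel units \cite[1.9]{Ka04}.

At a cusp where neither basis vector lies in $\mu_M$, the tame symbol is a root of unity. The cusps where the first basis vector lies in $\mu_M$ are killed by $\beta$. The remaining cusps are the $x_{a,b}$. There, up to roots of unity and a global inversion, the tame symbol is
$$\left(\frac{(1-\zeta_M^b)^{c^2}}{1-\zeta_M^{cb}}\right)^{\nu_M(a)},\qquad\nu_M(a):=\frac M2\Big(c^2B_2\big(\{\tfrac aM\}\big)-B_2\big(\{\tfrac{ca}M\}\big)\Big).$$

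Roots of unity do not contribute, because $\theta_2s_0$ is even and $p$ is odd. The $\nu_M$ form a measure $\nu$. The functional $\beta_s$ gives $x_{a,b}$ the weight $(\theta_1s)(a)(\theta_2s)(b)$. Thus
$$\beta_{s_0}({}_cz_1)=\pm\frac12\Big(\int\theta_1s_0\,d\nu\Big)\,\mathrm{cyc}(\theta_2s_0).$$
Here $\mathrm{cyc}(\phi)$ is the specialization at $\phi$ of the norm compatible system of cyclotomic units $(1-\zeta_M)^{c^2}/(1-\zeta_M^c)$.

For even $\phi$ of finite order, $\int\phi\,d\nu=-(c^2-\phi(c)^{-1})L_\Sigma(\phi,-1)$. At $\phi=\theta_1s_0=\varepsilon^{-2}$, the simple zero of the first factor cancels the simple pole of the $p$-adic zeta function. The Euler factors at $\Sigma_0$ become $1-1/l$. So the integral is non-zero.

The system of cyclotomic units is non-torsion on each even branch. Hence $\mathrm{cyc}(\theta_2s_0)\neq0$ for all but finitely many choices of $\theta_2$.
\end{proof}

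Let $Z$ be the cocycle of Proposition \ref{ratio}. Let $Z_2(h)(s)$ be the scalar by which $Z(h)$ acts on the target of $\beta_s$. Put $t_1:=\theta_1\varepsilon^2s$ and $t_2:=\theta_2\varepsilon s$. Let $\kappa_s$ be the image under $\beta_s$ of a cocycle representing ${}_cz_1$. On this quotient $(\mathbf g-1)^\dagger$ acts by $t_1(g)-1$. So \eqref{ident} becomes
$$Z_2(h)(s)\,\beta_s({}_c\delta_1)=(t_1(g)-1)\big[(t_2(g)-1)\kappa_s(h)-(t_2(h)-1)\kappa_s(g)\big].$$

At $s_0$ we have $t_1=1$ and $t_2(g)\neq1$. By Lemma \ref{bdry}, the bracket is non-zero at $s_0$ for some $h$. For this $h$, the right side has a simple zero at $s_0$. Since \eqref{bdelta} vanishes at $s_0$, we conclude that
\begin{equation}\label{nonzero}
Z_2(h)(s_0)\neq0.
\end{equation}

\subsection{Approximation by cusp forms}
Consider the weight two Eisenstein series with eigenvalues $l+(\theta_2\theta_1^{-1})(l)$. Its $U_p$-eigenvalue is $p$, so it is a point of slope one on the eigencurve \cite{Bu}. It is a limit of eigenforms of slope one and of integral weights tending to infinity. These are classical for large weight \cite{Co}. They are cuspidal, because no Eisenstein series of weight greater than two has slope one.

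After twisting by $\theta_1$, we obtain infinitely many newforms $f_i$, unramified outside $\Sigma$, whose pseudo-characters converge uniformly to $\theta_1\varepsilon\oplus\theta_2$. In a basis of eigenvectors for $\tau$, write
$$\rho_{f_i}^*=\begin{pmatrix}a_i&b_i\\c_i&d_i\end{pmatrix}.$$
Then $a_i\to\theta_1\varepsilon$, $d_i\to\theta_2$ and $b_i(h)c_i(h')\to0$, all uniformly. Extend the coefficients and rescale the basis so that $\sup|b_i|=\sup|c_i|$. For large $i$ this defines a lattice lifting $\rb$, and $\rho_{f_i}^*\to\theta_1\varepsilon\oplus\theta_2$ uniformly.

The element $Z(h)$ comes from $\T[[G]]\ho\Lambda$. So the lower right entry of $Z_{f_i}(h)(s_0)$ converges to $Z_2(h)(s_0)$.

Suppose that $\z_\Sigma(f_i)$ is integral for infinitely many $i$. For these $i$ we can compute $Z_{f_i}$ by \eqref{norm} from an integral cocycle. At $s_0$ we have $t_1=1$. Hence $\det(\mathbf g-1)\to0$, and
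$$(\mathbf h-1)(\mathbf g-1)^\dagger\to\diag(0,t_2(h)-1)\,\diag(t_2(g)-1,0)=0.$$
So $Z_{f_i}(h)(s_0)\to0$ along these $i$. This contradicts \eqref{nonzero}, and proves the first assertion of Theorem \ref{sharp}.

Each $\rho_{f_i}$ is a point of the universal lifting ring of $\rb$. A map satisfying (iii) would specialize to an integral map at that point. Together with Theorem \ref{main}, this proves the second assertion. \qed

\appendix
\section{Rigidity of Euler systems with coefficients in an order}

Let $p$ be odd, and let $A$ be a finite flat local $\OO$-algebra with residue field $\F$. Let $\rho:G\to\GL_2(A)$ be odd, with $\rb$ absolutely irreducible. Put $W:=\rho^*$.

\begin{prop}\label{rigid}
If $A$-linear maps $\z_{\Sigma,n}$ satisfy {\rm(i)} and {\rm(ii)}, then $\z_{\Sigma,1}\in\MM_\emptyset(W)\otimes\Lambda^\sharp$.
\end{prop}

We work on one local factor $\mathcal A$ of $A\otimes\Lambda^\sharp$. Its residue field is $k=\F((X))$. Put $\mathsf V:=\mathbf W\otimes k$ and $\mathsf V':=\mathsf V^*(1)$.

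An element $g$ with $\varepsilon(g)$ of infinite order has no eigenvalue $1$ on $\mathsf V$ or $\mathsf V'$. So these modules have no local invariants at finite places. Moreover, enlarging $\Sigma$ does not change cohomology over $\mathcal A$, and the Euler factors are units of $\mathcal A$.

For a prime $l\equiv1\bmod p$ outside $\Sigma$, let $\psi_l:G_\Q\to\F_p$ be a non-zero character of conductor $l$. Let $B_l:H^1(G,\mathsf V)\to H^2(G,\mathsf V)$ be cup product with $\psi_l$.

\begin{lemma}\label{span}
For every $m\geq1$, the $B_l$ with $l\equiv1\bmod p^m$ span $\Hom_k(H^1(G,\mathsf V),H^2(G,\mathsf V))$ over $k$.
\end{lemma}
\begin{proof}
By Poitou--Tate duality, $H^2(G,\mathsf V)$ is dual to the space of classes in $H^1(G,\mathsf V')$ which are trivial at $\Sigma$. Let $(y_b)$ be cocycles giving a basis of this space, and $(x_a)$ cocycles giving a basis of $H^1(G,\mathsf V)$. Given a non-zero matrix $(c_{ab})$, we must find $l$ with $\sum c_{ab}\langle B_lx_a,y_b\rangle\neq0$.

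The cocycle $\sum c_{ab}\,x_a\cup y_b$, with values in $k(1)$, is trivial at $\Sigma$. Since $H^2(G,\mu_p)$ injects into the local Brauer groups, it is the coboundary of a cochain $\gamma$. Take $l$ split in $\Q(\zeta_{p^m},\Sigma^{1/p})$. Then $\psi_l$ is locally trivial at $\Sigma$, and our sum reduces to a local term at $l$.

Up to sign, this term is the invariant of $\psi_l\cup\gamma_l$. Here $\gamma_l\in H^1(\Q_l,k(1))$ is the unramified class obtained by comparing $\gamma$ with a local trivialization of the $y_b$. So the term is non-zero if and only if $\gamma_l(\mathrm{Frob}_l)\neq0$. We have $\gamma_l(\mathrm{Frob}_l)=\Phi(\mathrm{Frob}_l)$, where
$$\Phi(g)=\gamma(g)\pm\sum c_{ab}\big\langle x_a(g),g(g-1)^{-1}y_b(g)\big\rangle$$
with a fixed sign. The function $\Phi$ is continuous on the open set where $\varepsilon(g)$ has infinite order. By Chebotarev's theorem, it suffices to find $g$ in this set which fixes $\Q(\zeta_{p^m},\Sigma^{1/p})$ and satisfies $\Phi(g)\neq0$.

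Let $U\subset G$ be the subgroup which is trivial under $\rb$ and fixes $\Q(\zeta_{p^\infty},\Sigma^{1/p})$. Some central element of $G/U$ acts on $\mathsf V$ and $\mathsf V'$ by distinct scalars, both different from $1$. So $\mathsf V\not\cong\mathsf V'$, and restriction to $U$ is injective on $H^1$ of either module. Both modules are absolutely irreducible. By Schur's lemma, the vectors $((x_a(h))_a,(y_b(h))_b)$ with $h\in U$ span $\bigoplus_a\mathsf V\oplus\bigoplus_b\mathsf V'$ over $k$.

For $h,h'\in U$ we have
$$\gamma([h,h'])=\pm\sum c_{ab}\big(\langle x_a(h),y_b(h')\rangle-\langle x_a(h'),y_b(h)\rangle\big).$$
The right side comes from a non-zero $k$-bilinear form on that direct sum. So $\gamma([h,h'])\neq0$ for some $h,h'\in U$. All $x_a$ and $y_b$ vanish at $[h,h']$, so
$$\Phi([h,h']g)=\Phi(g)+\gamma([h,h']).$$
Starting from any admissible $g$, one of $g$ and $[h,h']g$ works.
\end{proof}

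\begin{proof}[Proof of Proposition \ref{rigid}]
Let $[\mathcal A^{h+1}\xrightarrow{d}\mathcal A^h]$ be a minimal complex computing $R\Gamma(G,\mathbf W)\otimes\mathcal A$, with vector of minors $\Delta$. Let $z\in\ker d$ be the image under $\z_{\Sigma,1}$ of a basis of $Y(W)$. We must show $z\in\mathcal A\Delta$. We may assume $h\geq1$. By Krull's theorem it suffices to prove this modulo $p^j$, for each $j$.

Choose $\nu$ with $\mm_{\mathcal A}^\nu\subset p^j\mathcal A$, and put $e:=h\nu$. Choose $m$ so large that $(1+t)^{p^m}-1\in(p^j,t^{e+1})$. By Lemma \ref{span}, there are primes $l_1,\dots,l_s\equiv1\bmod p^m$ whose $B_{l_i}$ span all $h\times(h+1)$ matrices over $k$. The corresponding extension of $\Q$ with group $(\Z/p^m)^s$ gives the ring
$$\mathcal R:=\mathcal A[t_1,\dots,t_s]/\big((1+t_i)^{p^m}-1\big)_i.$$

Its cohomology is computed by a matrix $d'$ over $\mathcal R$ lifting $d$. Modulo $\mm_{\mathcal A}$ and terms of degree two, $d'\equiv\pm\sum t_iB_{l_i}$. By (ii), there is $z'\in\ker d'$ whose augmentation is a unit multiple of $z$.

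Lift $d'$ and $z'$ to polynomials in the $t_i$, and reduce modulo $p^j$. Substitute for the $t_i$ linear forms in two variables $y_1,y_2$, with coefficients in $\mathcal A$. We obtain $\widetilde d$ and $\widetilde z$ over $\mathcal R':=(\mathcal A/p^j)[[y_1,y_2]]$. We choose the linear forms so that, modulo $\mm_{\mathcal A}$ and terms of degree two,
$$\widetilde d\equiv y_1(I_h\mid0)+y_2(0\mid I_h).$$

Put $\mathfrak n:=(y_1,y_2)$, and let $\mathfrak d$ be the ideal of maximal minors of $\widetilde d$. Modulo $\mm_{\mathcal A}$ it equals $\mathfrak n^h$. Hence $\mathfrak d\supset\mathfrak n^e$. In particular $\mathfrak d$ has depth two. The Buchsbaum--Rim complex \cite[Theorem A2.10]{Ei} then shows that $\ker\widetilde d$ is generated by the vector of minors of $\widetilde d$.

By the choice of $m$,
$$\widetilde d\,\widetilde z\in\mathfrak n^{e+1}\mathcal R'^{\,h}\subset\mathfrak n\mathfrak d\,\mathcal R'^{\,h}\subset\mathfrak n\cdot\mathrm{Im}\,\widetilde d.$$
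So $\widetilde z\in\ker\widetilde d+\mathfrak n\mathcal R'^{\,h+1}$. Setting $y_1=y_2=0$ gives $z\in\mathcal A\Delta$ modulo $p^j$.
\end{proof}

\begin{thebibliography}{FK24}
\bibitem[BB]{BB} L. Berger, C. Breuil, Sur quelques repr\'esentations potentiellement cristallines de $\GL_2(\Q_p)$, Ast\'erisque 330 (2010).
\bibitem[BE]{BE} C. Breuil, M. Emerton, Repr\'esentations $p$-adiques ordinaires de $\GL_2(\Q_p)$ et compatibilit\'e local-global, Ast\'erisque 331 (2010).
\bibitem[BS]{BS} D. Burns, T. Sano, On the theory of higher rank Euler, Kolyvagin and Stark systems, IMRN (2021).
\bibitem[BH]{BH} C. Bushnell, G. Henniart, \emph{The local Langlands conjecture for $\GL(2)$}, Springer, 2006.
\bibitem[Bu]{Bu} K. Buzzard, Eigenvarieties, in \emph{$L$-functions and Galois representations}, Cambridge, 2007.
\bibitem[Ca]{Ca} B. Cais, The geometry of Hida families II, Compos. Math. 154 (2018).
\bibitem[Ch]{Ch} G. Chenevier, The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings, in \emph{Automorphic forms and Galois representations} 1, Cambridge, 2014.
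\bibitem[Co]{Co} R. Coleman, Classical and overconvergent modular forms of higher level, J. Th\'eor. Nombres Bordeaux 9 (1997).
\bibitem[CDP]{CDP} P. Colmez, G. Dospinescu, V. Pa\v{s}k\={u}nas, The $p$-adic local Langlands correspondence for $\GL_2(\Q_p)$, Camb. J. Math. 2 (2014).
\bibitem[CW]{CW} P. Colmez, S. Wang, Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson-Kato, arXiv:2104.09200.
\bibitem[Ei]{Ei} D. Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Springer, 1995.
\bibitem[Em]{Em} M. Emerton, Ordinary parts of admissible representations of $p$-adic reductive groups I, Ast\'erisque 331 (2010).
\bibitem[EP]{EP} M. Emerton, V. Pa\v{s}k\={u}nas, On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras, J. \'Ec. polytech. Math. 7 (2020).
\bibitem[FeW]{FeW} B. Ferrero, L. Washington, The Iwasawa invariant $\mu_p$ vanishes for abelian number fields, Ann. of Math. 109 (1979).
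\bibitem[FW]{FW} O. Fouquet, X. Wan, The Iwasawa Main Conjecture for universal families of modular motives, arXiv:2107.13726.
\bibitem[FK06]{FK06} T. Fukaya, K. Kato, A formulation of conjectures on $p$-adic zeta functions in noncommutative Iwasawa theory, Proc. St. Petersburg Math. Soc. XII (2006).
\bibitem[FK24]{FK24} T. Fukaya, K. Kato, On conjectures of Sharifi, Kyoto J. Math. 64 (2024).
\bibitem[Ka93]{Ka93} K. Kato, Lectures on the approach to Iwasawa theory for Hasse--Weil $L$-functions via $B_{\rm dR}$, I, Lecture Notes in Math. 1553 (1993).
\bibitem[Ka04]{Ka04} K. Kato, $p$-adic Hodge theory and values of zeta functions of modular forms, Ast\'erisque 295 (2004).
\bibitem[KM]{KM} N. Katz, B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton, 1985.
\bibitem[MW]{MW} B. Mazur, A. Wiles, Class fields of abelian extensions of $\Q$, Invent. Math. 76 (1984).
\bibitem[Na]{Na} K. Nakamura, Zeta morphisms for rank two universal deformations, Invent. Math. 234 (2023); arXiv:2006.13647.
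\bibitem[Pan]{Pan} L. Pan, On locally analytic vectors of the completed cohomology of modular curves, Forum Math. Pi 10 (2022).
\bibitem[PT]{PT} V. Pa\v{s}k\={u}nas, S.-N. Tung, Finiteness properties of the category of mod $p$ representations of $\GL_2(\Q_p)$, Forum Math. Sigma 9 (2021).
\bibitem[SK]{SK} R. Sakamoto, M. Kurihara, Rigidity of Euler systems, arXiv:2612.45767.
\bibitem[WE]{WE} C. Wang-Erickson, Algebraic families of Galois representations and moduli spaces, Math. Ann. 371 (2018).
\bibitem[Wu]{Wu} C. Wuthrich, On the integrality of modular symbols and Kato's Euler system for elliptic curves, Doc. Math. 19 (2014).
\bibitem[Xu]{Xu} R. Xu, Higher-rank Euler system arguments without big-image hypotheses, arXiv:2612.43967.
\bibitem[Zh]{Zh} X. Zhang, Modular points and dimensions of Eisenstein deformation spaces, arXiv:2512.21249.
\end{thebibliography}

\end{document}
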